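\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title[Least Action and Mean Field Limit]{Least Action and Mean Field Limit for the Vlasov--Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the three-dimensional gravitational Vlasov--Poisson system from Newton's equations for $N$ equal point masses, with the exact force, no cutoff and no noise, for orbits of least action. When initial and final positions are prescribed, the limit holds on every time interval and for all bounded data. For independent data the rate is $N^{-1/3}$. For the Cauchy problem, any configuration close to a smooth density can be changed by a vanishing amount so that every particle follows its Vlasov characteristic. This holds up to an explicit time independent of $N$, which is arbitrary for small data. In particular we construct chaotic initial laws, with density at most $C^N$, for which chaos propagates. The Cauchy problem with exactly independent positions and velocities is not settled here.
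\end{abstract}

\maketitle

\section{Introduction}
This paper is about $N$ equal point masses in $\R^3$ which attract each other by Newton's law. In the mean field scaling their positions solve
\begin{equation}\label{newton}
\ddot x_i=\frac1N\sum_{j\ne i}\nabla g(x_i-x_j),\qquad g(x)=\frac1{|x|}.
\end{equation}
We write $z_i=(x_i,\dot x_i)$, $r_{ij}=|x_i-x_j|$, and
\[
f_N(t)=\frac1N\sum_i\delta_{z_i(t)},\qquad \mu_N(t)=\frac1N\sum_i\delta_{x_i(t)}.
\]
The expected limit of $f_N$ is a solution of the gravitational Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+\nabla U\cdot\nabla_vf=0,\qquad U=g\star\rho,\qquad\rho=\int f\,dv.
\end{equation}
Our objective is to obtain this limit with the exact force, on time intervals which do not shrink as $N\to\infty$.

For first order gradient flows, the modulated energy of Serfaty \cite{Se} and the modulated free energy of Bresch, Jabin and Wang \cite{BJW} reach the Coulomb singularity and go beyond it. The last section of \cite{BJW} names Hamiltonian systems as an open direction, and \eqref{newton} is the basic example.

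For second order systems the limit is known for Lipschitz forces \cite{BH,Do}, for forces of size $|x|^{-\alpha}$ with $\alpha<1$ \cite{HJ}, and for locally square integrable forces \cite{BDJ}. Duerinckx and Jabin \cite{DJ} recently reached $L^{2-\eta}_{loc}$ for small $\eta$, which covers the Coulomb force in dimension two. In dimension three the available results require one of the following:
\begin{itemize}
\item a cutoff of the force, at distance about $N^{-1/3}$ in \cite{LP} and $N^{-5/12}$ in \cite{FP};
\item noise, as in \cite{FW} for the repulsive Coulomb force and short times, or in \cite{NN} for sub-Coulomb forces;
\item a repulsive force and monokinetic data, as in the appendix of \cite{Se} by Duerinckx and Serfaty.
\end{itemize}
See \cite{Ro} for a survey. To our knowledge it was not known whether a general smooth solution of \eqref{VP} is the limit of \emph{any} sequence of solutions of \eqref{newton} on a fixed time interval.

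We prove the limit for orbits which minimize the action, and we show that such orbits exist near every configuration which approximates a smooth density. Two facts are used. First, an attractive potential enters the action with the sign which makes the modulated energy positive. Second, minimality implies that the time-averaged density around \emph{each} particle is bounded at \emph{all} scales, uniformly in $N$. This is the control of close encounters which is missing for general orbits. The price is that the initial data of our orbits are selected by a minimization. They are close to independent data, but they are not independent.

Several ideas are borrowed. Averaging over displacements of one body is Marchal's way of excluding collisions at fixed $N$ \cite{Ma,Ch,FT}. We turn it into an estimate which is uniform in $N$. Actions on measures of paths go back to Brenier \cite{Br}. The continuum action with a Newtonian term was studied in the monokinetic case by Loeper \cite{Lo}, in connection with the reconstruction of galaxy orbits proposed by Peebles \cite{Pe}. The smearing of point masses is due to Onsager \cite{On}.

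Section 2 introduces the modulated action and Section 3 states the results. Section 4 contains the averaging lemma. Section 5 treats the two-point problem and Section 6 gives the estimates along a classical solution. Section 7 concludes the proofs for the Cauchy problem. Section 8 is about small data, and Section 9 lists what remains open.

\section{The action provides the modulated quantity}
Fix $I=[a,b]$. For $0<\tau<|I|/2$ put $I_\tau=[a+\tau,b-\tau]$. The action of a path $X=(x_1,\dots,x_N)\in H^1(I;\R^{3N})$ is
\[
\A_N(X)=\int_I\Big(\frac1{2N}\sum_i|\dot x_i|^2+\frac1{2N^2}\sum_{i\ne j}g(x_i-x_j)\Big)dt .
\]
We call $X$ a \emph{least action orbit} on $I$ if it minimizes $\A_N$ among the paths with the same endpoints $e_i=(x_i(a),x_i(b))$.

Let $\eta$ be a probability measure on $C(I;\R^3)$. Its \emph{density} $\rho_t$ is the law of $\omega(t)$ under $\eta$, and its \emph{endpoint law} is the law of $(\omega(a),\omega(b))$. Its action is
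\[
\A(\eta)=\frac12\iint_I|\dot\omega|^2\,dt\,d\eta(\omega)+\frac12\int_I\|\rho_t\|_g^2\,dt,
\]
where
\[
\|\nu\|_g^2=\iint g(x-y)\,d\nu(x)\,d\nu(y)=\frac1{4\pi}\|\nabla g\star\nu\|_{L^2}^2 .
\]
Let $\eta$ and $\eta'$ have finite action and densities $\rho$ and $\rho'$. Put $U=g\star\rho$ and
\[
\cS(\omega)=\int_I\Big(\frac12|\dot\omega|^2+U(t,\omega(t))\Big)dt,\qquad
\cL(\eta'|\eta)=\int\cS\,d\eta'-\int\cS\,d\eta .
\]
Expanding the square gives the \emph{modulated action}
\begin{equation}\label{mod}
\A(\eta')-\A(\eta)=\cL(\eta'|\eta)+\frac12\int_I\|\rho'_t-\rho_t\|_g^2\,dt .
\end{equation}
The last term is a modulated energy. The term $\cL$ is affine in $\eta'$, and it takes the place of the relative entropy in the modulated free energy.

\begin{Lemma}\label{convex}
Let $\eta$ minimize $\A$ among the measures with endpoint law $\gamma$. Then $\cL(\eta'|\eta)\ge0$ for every $\eta'$ of finite action with endpoint law $\gamma$. All minimizers have the same density.
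\end{Lemma}
\begin{proof}
Apply \eqref{mod} to $(1-\theta)\eta+\theta\eta'$, divide by $\theta$ and let $\theta\to0$. This gives $\cL(\eta'|\eta)\geq0$. If $\eta'$ is also a minimizer, both terms on the right of \eqref{mod} vanish. So $\rho'_t=\rho_t$ for almost every $t$, and for every $t$ by weak continuity.
\end{proof}

We recall Newton's theorem:
\begin{equation}\label{sphere}
\text{the mean of $g$ over the sphere of center $x$ and radius $r$ is }\ \frac1{\max(|x|,r)} .
\end{equation}
Let $\beta_r$ be the normalized indicator of the ball $B(0,r)$, and let $g_r=g\star\beta_r\star\beta_r$. By \eqref{sphere}, $g_r$ is Lipschitz and $C^1$, and
\begin{equation}\label{gr}
0\le g_r\le\min\Big(g,\frac Cr\Big),\qquad \nabla g_r(0)=0,\qquad
|\nabla g-\nabla g_r|\le\frac{\mathbf 1_{|x|\le2r}}{|x|^2}.
\end{equation}
We use the cutoff
\[
\chi(t)=\min\big(1,(\operatorname{dist}(t,\partial I)/\tau)^{2/3}\big).
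\]
It equals $1$ on $I_\tau$, it belongs to $H^1_0(I)$, and $1/\chi$ is integrable.

Given $X$, let $\eta_N=\frac1N\sum_i\delta_{x_i(\cdot)}$. Let $\eta_N^\delta$ be the law of the path $x_i+\delta\chi u$, where $i$ is uniform in $\{1,\dots,N\}$ and $u$ is uniform in the unit ball. It has the same endpoint law as $\eta_N$, and its density is $\mu_N(t)\star\beta_{\delta\chi(t)}$.

\begin{Lemma}\label{smear}
There is $C$, depending only on $|I|$ and $\tau$, such that
\[
\A(\eta_N^\delta)\le\A_N(X)+C\Big(\delta^2+\frac1{N\delta}\Big).
\]
\end{Lemma}
\begin{proof}
Since $u$ is centered, the kinetic part increases by at most $\frac12\delta^2\int\dot\chi^2$. The potential part is $\frac1{2N^2}\sum_{i,j}\int g_{\delta\chi}(x_i-x_j)\,dt$. Use $g_{\delta\chi}\le g$ for $i\ne j$, and $g_{\delta\chi}\le C/(\delta\chi)$ for $i=j$.
\end{proof}

\section{Assumptions and main results}
Least action orbits exist for all endpoints. They have no collision in $(a,b)$ and solve \eqref{newton} there (Lemma \ref{average}). When the endpoints are random, we take any measurable choice of orbit. Such a choice exists because $\A_N$ is lower semicontinuous and, for bounded endpoints, has compact sublevel sets. Convergence of measures always means weak convergence.

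\medskip
\noindent I) {\bf The two-point problem.} Here no regularity of the data and no restriction on the time are needed.

\begin{Theorem}\label{two}
Let $I$ be any compact interval and let $\gamma$ be any compactly supported probability measure on $\R^3\times\R^3$. Then $\A$ has minimizers with endpoint law $\gamma$. Their common density $\rho$ belongs to $L^2(I_\tau\times\R^3)$ for every $\tau$. Put $U=g\star\rho$, and let $X^N$ be least action orbits on $I$ with endpoints $e_1,\dots,e_N$.

\smallskip
\noindent{\rm(i)} Assume that the $e_i$ stay in a bounded set and that $\frac1N\sum_i\delta_{e_i}\to\gamma$. Then $\mu_N(t)\to\rho_t$ for all $t\in I$. Every subsequence has a further subsequence along which $f_N(t)\to f_t$ for all $t\in(a,b)$, where $f$ is a weak solution of \eqref{VP} with density $\rho$.

\smallskip
\noindent{\rm(ii)} Assume that the $e_i$ are independent with law $\gamma$, and put $\delta=N^{-1/3}$. Then
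\begin{align}
&\E\int_{I_\tau}\|\nabla g\star\mu_N\star\beta_\delta-\nabla U\|_{L^2}^2\,dt\le CN^{-2/3},\label{field}\\
&\E\,\frac1N\sum_i\int_{I_\tau}|\ddot x_i-(\beta_\delta\star\nabla U)(t,x_i)|\,dt\le CN^{-1/3},\label{accel}
\end{align}
where $C$ depends only on $|I|$ and $\tau$.
\end{Theorem}

\noindent II) {\bf The Cauchy problem.} Let $f_0\in C^1_c(\R^6)$ be a probability density. By \cite{Pf} (see also \cite{Re}), \eqref{VP} has a unique $C^1$ solution $f$ on $\R\times\R^6$ with datum $f_0$. On bounded time intervals its support is bounded, and so are $\rho$, $\nabla U$ and $\nabla^2U$. A \emph{characteristic} is a solution of $\ddot\omega=\nabla U(t,\omega)$. We write $\Phi_t$ for the corresponding flow on $\R^6$.

\smallskip
\noindent II-1) {\it Convergence.} Minimality on short windows is enough for the limit to hold on any time interval.

\begin{Theorem}\label{cauchy}
Let $T,\tau>0$ be arbitrary. Let $X^N$ be paths on $[-\tau,T+\tau]$ which are least action orbits on every subinterval of length at most $3\tau$. Assume that the $z_i(0)$ stay in a bounded set and that $f_N(0)\to f_0$. Then
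\[
\max_i\sup_{0\le t\le T}|z_i(t)-\Phi_t(z_i(0))|\to0 .
\]
In particular $f_N(t)\to f_t$ for all $t\in[0,T]$.
\end{Theorem}

\noindent II-2) {\it Existence of converging orbits.} Let $\lambda(t)\geq 0$ be the supremum over $x$ of the largest eigenvalue of $-\nabla^2U(t,x)$. We assume that, for some $\kappa>0$,
\begin{equation}\label{H}
\int_0^T\lambda\,\xi^2\,dt\le(1-\kappa)\int_0^T\dot\xi^2\,dt\qquad\text{for all }\xi\in H^1_0(0,T).
\end{equation}
This excludes conjugate points along the characteristics. By Wirtinger's inequality it holds as soon as
\[
T^2\sup_{0\le t\le T}\|\nabla^2U(t)\|_{L^\infty}<\pi^2 .
\]
So every $f_0$ is allowed, up to a time which does not depend on $N$.

\begin{Theorem}\label{exist}
Assume \eqref{H}.

\smallskip
\noindent{\rm(i)} Let $\zeta_1,\dots,\zeta_N$ be points, depending on $N$, in a fixed bounded subset of $\R^6$, with $\frac1N\sum_i\delta_{\zeta_i}\to f_0$. Then \eqref{newton} has collision-free solutions on $[0,T]$ such that
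\[
\max_i\sup_{0\le t\le T}|z_i(t)-\Phi_t(\zeta_i)|\to0 .
\]

\noindent{\rm(ii)} If the $\zeta_i$ are independent with law $f_0$, these solutions can be chosen so that
\begin{equation}\label{rate}
\E\,\frac1N\sum_i\sup_{0\le t\le T}|z_i(t)-\Phi_t(\zeta_i)|\le CN^{-1/3},
\end{equation}
and so that the law $F_N(t)$ of $(z_1(t),\dots,z_N(t))$ is symmetric and has a density bounded by $C^N$. Its marginals satisfy, for all $k\le N$,
\[
\sup_{0\le t\le T}W_1\big(F_{N,k}(t),f_t^{\otimes k}\big)\le C\,k\,N^{-1/3}.
\]
Here $C$ depends only on $f_0$ and $T$.
\end{Theorem}

\begin{Remark}
Part (ii) is propagation of chaos for the exact Newtonian flow, starting from the $f_0$-chaotic law $F_N(0)$. The change made to the independent sample is of order $N^{-1/3}$ on average, whereas neighboring points in phase space are about $N^{-1/6}$ apart. The bound $C^N$ shows that the data we construct occupy a volume at least $C^{-N}$.
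\end{Remark}

\section{An averaging lemma}
The control of the singularity rests on the following estimate. Its constants depend neither on $N$ nor on the endpoints.

\begin{Lemma}\label{average}
A least action orbit exists for any endpoints. For every such orbit, every $i$ and all $\delta>0$,
\begin{align}
\int_{I_\tau}\frac1N\sum_{j\ne i}\frac{\mathbf 1_{r_{ij}\le\delta}}{r_{ij}}\,dt&\le\frac{8\,\delta^2}\tau,\label{pot}\\
\int_{I_\tau}\frac1N\sum_{j\ne i}\frac{\mathbf 1_{r_{ij}\le\delta}}{r_{ij}^2}\,dt&\le\frac{32\,\delta}\tau.\label{force}
\end{align}
The orbit has no collision in $(a,b)$ and solves \eqref{newton} there. Moreover
\begin{equation}\label{kin}
\int_I|\dot x_i|^2\,dt\le\frac{|x_i(b)-x_i(a)|^2}{|I|}+C(|I|).
\end{equation}
\end{Lemma}

\begin{proof}
{\it Existence.} Let $\ell_i$ be the affine path with endpoints $e_i$. Let $u_1,\dots,u_N$ be independent and uniform on the unit sphere, and put $y_i=\ell_i+\chi u_i$. By \eqref{sphere}, $\E\,g(y_i-y_j)\le1/\chi$, which is integrable. Hence some path has finite action. The action is coercive in $H^1$, and it is weakly lower semicontinuous by Fatou's lemma. So a minimizer exists.

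\smallskip
\noindent{\it Moving one particle.} When the other paths are fixed, $x_i$ minimizes
\begin{equation}\label{one}
y\mapsto\int_I\Big(\frac12|\dot y|^2+\frac1N\sum_{j\ne i}g(y-x_j)\Big)dt
\end{equation}
among paths with endpoints $e_i$, and the minimum is finite. Comparing with $\ell_i+\chi u$, averaged over $u$ in the unit sphere, gives \eqref{kin}.

Now let $\theta$ equal $1$ on $I_\tau$, vanish at $a$ and $b$, and be affine in between. Then $\int\dot\theta^2=2/\tau$. Insert $y=x_i+2\delta\theta u$ in \eqref{one} and average over $u$ in the unit sphere. The kinetic part increases by exactly $4\delta^2/\tau$. By \eqref{sphere}, each term $g(y-x_j)$ is replaced by $1/\max(r_{ij},2\delta\theta)$, so none of these terms increases at any time. Minimality gives
\[
\int_{I_\tau}\frac1N\sum_{j\ne i}\Big(\frac1{r_{ij}}-\frac1{2\delta}\Big)_+dt\le\frac{4\delta^2}\tau .
\]
For $r_{ij}\le\delta$ the bracket is at least $1/(2r_{ij})$. This proves \eqref{pot}.

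For $2^{-k-1}\delta<r\le2^{-k}\delta$ we have $r^{-2}\le2^{k+1}\delta^{-1}r^{-1}$. Applying \eqref{pot} at the scales $2^{-k}\delta$ bounds the left side of \eqref{force} by $\sum_{k\ge0}16\cdot2^{-k}\delta/\tau=32\delta/\tau$.

\smallskip
\noindent{\it No collision.} Suppose that $r_{ij}(t_0)=0$ for some $t_0\in(a,b)$, and choose $\tau$ so that $t_0$ is interior to $I_\tau$. Since $X\in H^1$, we have $r_{ij}(t)\le C|t-t_0|^{1/2}$. So $r_{ij}\le\delta$ during a time at least $c\delta^2$, and the left side of \eqref{pot} is at least $c\delta/N$. This is impossible for small $\delta$. In the absence of collisions, \eqref{newton} is the Euler--Lagrange equation of $\A_N$.
\end{proof}

By \eqref{pot}, $\int_{I_\tau}\frac1N\#\{j\ne i:r_{ij}\le2\delta\}\,dt\le64\delta^3/\tau$. Since $\beta_\delta\star\beta_\delta\le C\delta^{-3}\mathbf 1_{|x|\le2\delta}$, it follows that
\begin{equation}\label{L2}
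\int_{I_\tau}\|\mu_N\star\beta_\delta\|_{L^2}^2\,dt\le\frac C\tau+\frac{C\,|I|}{N\delta^3}.
\end{equation}

\section{Control of terms for the two-point problem}
\subsection{A compactness result}
\begin{Lemma}\label{compact}
Let $X^N$ be collision-free solutions of \eqref{newton} on a compact interval $J$. Assume that there is $M$ such that, for all $N$, $i$ and $\delta$,
\begin{equation}\label{short}
\inf_J|z_i|\le M,\qquad\int_J\frac1N\sum_{j\ne i}\frac{\mathbf 1_{r_{ij}\le\delta}}{r_{ij}^2}\,dt\le M\delta .
\end{equation}
Then all the paths $x_i$ lie in a fixed compact subset of $C^1(J;\R^3)$.

Take a subsequence along which $\eta_N\to\eta$, and let $\rho^\eta$ be the density of $\eta$. Let $\Gamma$ be the set of accumulation points in $C^1$ of sequences $x^N_{i_N}$ along this subsequence. Then $\Gamma$ contains the support of $\eta$. Every $\omega\in\Gamma$ satisfies
\begin{equation}\label{shortlim}
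\int_J\int_{|y-\omega(t)|<\delta}\frac{d\rho^\eta_t(y)}{|y-\omega(t)|^2}\,dt\le M\delta\quad\text{for all }\delta>0,
\end{equation}
and $\dot\omega$ is absolutely continuous with $\ddot\omega=(\nabla g\star\rho^\eta_t)(\omega)$.
\end{Lemma}

\begin{proof}
Splitting the force at distance $\delta$ gives
\[
|\dot x_i(t)-\dot x_i(s)|\le M\delta+\delta^{-2}|t-s| .
\]
With $\delta=|t-s|^{1/3}$ we see that the paths are bounded in $C^{1,1/3}(J)$, which gives the compactness. Every neighborhood of a point in the support of $\eta$ has positive $\eta_N$-measure for large $N$, so this support lies in $\Gamma$.

For fixed $L$, the function $\min(L,|y|^{-2})\mathbf 1_{|y|<\delta}$ is bounded and lower semicontinuous. With this function in \eqref{short}, adding the term $j=i$ costs $L|J|/N$. Letting $N\to\infty$ and then $L\to\infty$ gives \eqref{shortlim}.

Let $K_\delta=\vartheta(|x|/\delta)\nabla g$, where $\vartheta$ is Lipschitz with values in $[0,1]$, vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. By \eqref{short},
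\[
\Big|\dot x_i(t)-\dot x_i(s)-\int_s^t(K_\delta\star\mu_N)(x_i)\Big|\le M\delta .
\]
As $K_\delta$ is bounded and Lipschitz, the same inequality holds for $\omega$ and $\rho^\eta$. By \eqref{shortlim}, replacing $K_\delta$ by $\nabla g$ then costs at most $M\delta$. It remains to let $\delta\to0$.
\end{proof}

\subsection{Identification of the limit}
We prove the first assertions of Theorem \ref{two} together with part (i). Any $\gamma$ is a limit of empirical measures with bounded supports, so we may start from orbits as in (i).

By \eqref{kin}, the paths lie in a compact subset of $C(I;\R^3)$. By \eqref{force} and \eqref{kin}, Lemma \ref{compact} applies on every $I_\tau$. Along a subsequence, $\eta_N$ therefore converges to a measure $\eta$ with endpoint law $\gamma$, both on $C(I;\R^3)$ and on every $C^1(I_\tau;\R^3)$.

Let $f_t$ be the law of $(\omega(t),\dot\omega(t))$ under $\eta$. Then $f_N(t)\to f_t$ for $t\in(a,b)$. Letting $N\to\infty$ and then $\delta\to0$ in \eqref{L2} shows that $\rho^\eta\in L^2(I_\tau\times\R^3)$. By Lemma \ref{compact}, $\eta$ is concentrated on solutions of $\ddot\omega=(\nabla g\star\rho^\eta_t)(\omega)$, and the force is locally integrable for $df_t\,dt$. Differentiating test functions along these paths shows that $f$ is a weak solution of \eqref{VP}.

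We now show that $\eta$ is a minimizer. The kinetic term is lower semicontinuous. Also
\[
\iint\min(g,L)(x-y)\,d\mu_N(x)\,d\mu_N(y)\le\frac1{N^2}\sum_{i\ne j}g(x_i-x_j)+\frac LN .
\]
Letting $N\to\infty$ and then $L\to\infty$ gives
\begin{equation}\label{liminf}
\A(\eta)\le\liminf\A_N(X^N).
\end{equation}

Let $\eta'$ have finite action, endpoint law $\gamma$ and density $\rho'$. Since $\frac1N\sum_i\delta_{e_i}\to\gamma$ in the distance $W_2$, we can write $\gamma=\frac1N\sum_i\gamma_i$ with probability measures $\gamma_i$ such that
\[
\frac1N\sum_i\int|e-e_i|^2\,d\gamma_i(e)\to0 .
\]
Independently for each $i$, draw endpoints from $\gamma_i$, and then a path $\omega_i$ from $\eta'$ conditioned on these endpoints. The average of the laws of the $\omega_i$ is $\eta'$.

Let $\ell_i$ be the affine path such that $\omega_i+\ell_i$ has endpoints $e_i$. Then $\frac1N\sum_i\E\|\ell_i\|_{C^1}^2\to0$. Consider the competitor
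\[
y_i=\omega_i+\ell_i+\eps\chi u_i ,
\]
where the $u_i$ are independent and uniform in the unit ball. Its mean kinetic part is at most that of $\eta'$ plus $C\eps^2+o(1)$. For $i\ne j$,
\[
\E\,g(y_i-y_j)=\E\,g_{\eps\chi}(\omega_i-\omega_j+\ell_i-\ell_j)\le\frac C{\eps\chi}.
\]
For each $t\in(a,b)$ the function $g_{\eps\chi(t)}$ is Lipschitz, nonnegative and at most $g$. Therefore
\[
\limsup_N\frac1{N^2}\sum_{i\ne j}\E\,g(y_i(t)-y_j(t))\le\|\rho'_t\|_g^2 .
\]
Since $1/\chi$ is integrable, we may integrate this inequality in time. The minimality of $X^N$ then gives
\[
\limsup\A_N(X^N)\le\A(\eta')+C\eps^2 .
\]
Let $\eps\to0$ and use \eqref{liminf}. We find that $\eta$ is a minimizer. (Measures $\eta'$ of finite action exist: $\A_N(X^N)$ is bounded by the competitor used for existence in Lemma \ref{average}, so $\eta$ is one.)

By Lemma \ref{convex}, $\rho^\eta$ does not depend on the subsequence. Hence the whole sequence $\mu_N(t)$ converges. This proves (i). \qed

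\subsection{The rate}
We prove Theorem \ref{two}(ii). Let $\eta$ be a minimizer with endpoint law $\gamma$. If $\omega_1,\dots,\omega_N$ are independent with law $\eta$, their endpoints are independent with law $\gamma$. They are competitors for these endpoints, so
\[
\E\,\A_N(X^N)\le\E\,\A_N(\omega_1,\dots,\omega_N)\le\A(\eta).
\]
With $\delta=N^{-1/3}$, Lemma \ref{smear} gives $\E\,\A(\eta_N^\delta)\le\A(\eta)+CN^{-2/3}$.

Apply \eqref{mod} to $\eta'=\eta_N^\delta$ and take expectations. Since $\cL$ is affine,
\begin{equation}\label{key}
\cL(\E\eta_N^\delta\,|\,\eta)+\frac12\,\E\int_I\|\mu_N\star\beta_{\delta\chi}-\rho\|_g^2\,dt\le CN^{-2/3}.
\end{equation}
The averaged measure $\E\eta_N^\delta$ has finite action by convexity, and its endpoint law is exactly $\gamma$. By Lemma \ref{convex}, the first term of \eqref{key} is nonnegative. As $\chi=1$ on $I_\tau$, this proves \eqref{field}.

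Next put $G=\nabla g\star\mu_N\star\beta_\delta-\nabla U$. Since $\nabla g_\delta(0)=0$,
\[
\ddot x_i-(\beta_\delta\star\nabla U)(x_i)=\frac1N\sum_{j\ne i}(\nabla g-\nabla g_\delta)(x_i-x_j)+(\beta_\delta\star G)(x_i).
\]
By \eqref{gr} and \eqref{force}, the norm of the first term in $L^1(I_\tau)$ is at most $64\delta/\tau$. For the second term,
\[
\frac1N\sum_i|\beta_\delta\star G|(x_i)\le\|G\|_{L^2}\,\|\mu_N\star\beta_\delta\|_{L^2}.
\]
Since $N\delta^3=1$, the Cauchy--Schwarz inequality with \eqref{L2} and \eqref{field} gives \eqref{accel}. \qed

\section{Control of terms along a classical solution}
In this section $f$ is the classical solution and \eqref{H} holds. The same inequality then holds with $\kappa/2$ on $I=[-\tau,T+\tau]$, for some $\tau>0$.

Indeed, otherwise there would be $\tau_n\to0$ and $\xi_n\in H^1_0(-\tau_n,T+\tau_n)$ with $\int\dot\xi_n^2=1$ and $\int\lambda\xi_n^2>1-\kappa/2$. A subsequence would converge uniformly to some $\xi\in H^1_0(0,T)$ with $\int\dot\xi^2\le1$. Since $\lambda$ is locally bounded, this would contradict \eqref{H}.

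We fix this interval $I=[a,b]$, so that $I_\tau=[0,T]$, and we rename $\kappa/2$ as $\kappa$. Let $\bar\eta$ be the law on $C(I;\R^3)$ of the characteristic whose data at time $0$ have law $f_0$. Let $\gamma$ be its endpoint law. The functional $\cS$ is taken with the classical potential $U$.

\subsection{Coercivity}
\begin{Lemma}\label{coercive}
If $\bar\omega$ is a characteristic and $\omega\in H^1(I;\R^3)$ has the same endpoints, then
\begin{equation}\label{coer}
\cS(\omega)-\cS(\bar\omega)\ge\frac\kappa2\int_I|\dot\omega-\dot{\bar\omega}|^2\,dt .
\end{equation}
A characteristic is determined by its endpoints, and $\bar\eta$ minimizes $\A$ among the measures with endpoint law $\gamma$. Moreover $\gamma$ has a bounded density.
\end{Lemma}

\begin{proof}
Let $\xi=\omega-\bar\omega$. Integrating by parts and using $\ddot{\bar\omega}=\nabla U(\bar\omega)$,
\[
\cS(\omega)-\cS(\bar\omega)=\int_I\Big(\frac12|\dot\xi|^2+U(\omega)-U(\bar\omega)-\nabla U(\bar\omega)\cdot\xi\Big)dt
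\ge\frac12\int_I\big(|\dot\xi|^2-\lambda|\xi|^2\big)dt .
\]
This gives \eqref{coer}. If $\omega$ is also a characteristic, exchanging the two paths shows that $\xi=0$. By \eqref{coer}, $\cL(\eta'|\bar\eta)\ge0$ for all $\eta'$ of finite action with endpoint law $\gamma$. So $\bar\eta$ is a minimizer by \eqref{mod}.

Now let $\xi$ be the difference of any two characteristics. Then $\ddot\xi=Q(t)\xi$, where $Q$ is symmetric, bounded, and satisfies $-Q\le\lambda$. Write $\xi=\ell+\xi_0$ with $\ell$ affine and $\xi_0\in H^1_0$. Then
\[
\int_I|\dot\xi_0|^2=-\int_I Q\xi\cdot\xi_0\le(1-\kappa)\int_I|\dot\xi_0|^2+C\|\ell\|_\infty\|\xi_0\|_\infty .
\]
Hence $\|\xi\|_{H^1}\le C\|\ell\|_\infty$, and the equation gives $\|\xi\|_{C^1}\le C\|\ell\|_\infty$. So the data of a characteristic at time $0$ are a Lipschitz function of its endpoints. It follows that $\gamma\le C\|f_0\|_\infty$.
\end{proof}

\subsection{Control of the joint law}
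The next lemma uses that the $N$-body potential is harmonic. The computation is the one behind the Bishop--Gromov volume comparison.

\begin{Lemma}\label{volume}
Let $X$ be a least action orbit on $I$ whose endpoints $(X(a),X(b))$ have a density bounded by $M$ on $\R^{6N}$. Then, for each $t\in I$, the law of $(X(t),\dot X(t))$ has a density bounded by $M|I|^{3N}$.
\end{Lemma}

\begin{proof}
Almost surely there is no collision at $a$ or $b$, so $X$ is a smooth collision-free solution on all of $I$. Put $n=3N$ and write \eqref{newton} as
\[
\ddot X=\nabla W(X),\qquad W=\frac1{2N}\sum_{i\ne j}g(x_i-x_j).
\]
Note that $\Delta W=0$ away from collisions.

Let $\mathcal O$ be the open set of data at time $a$ whose solution has no collision on $I$. On $\mathcal O$ define $\Psi(X(a),\dot X(a))=(X(a),X(b))$. This map is smooth and its Jacobian is $\det Y(b)$, where
\[
\ddot Y=\nabla^2W(X)\,Y,\qquad Y(a)=0,\qquad\dot Y(a)=\mathrm{Id}.
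\]
Along a minimizer there is no conjugate point in $(a,b)$, by Jacobi's necessary condition. So $\det Y>0$ on $(a,b)$. The matrix $B=\dot YY^{-1}$ is symmetric and satisfies $\dot B+B^2=\nabla^2W$. Taking traces,
\[
\frac d{dt}\operatorname{tr}B=-\operatorname{tr}B^2\le-\frac{(\operatorname{tr}B)^2}n .
\]
Since $\operatorname{tr}B=\frac d{dt}\log\det Y$, this says that $(\det Y)^{1/n}$ is concave. This function vanishes at $a$ with slope $1$, so $0\le\det Y(b)\le|I|^n$.

Thus the data of $X$ at time $a$ lie in the set $\mathcal G\subset\mathcal O$ where $|\det D\Psi|\le|I|^n$. For any Borel set $E$, the area formula gives
\[
\mathbb P\big((X(a),\dot X(a))\in E\big)\le M\,|\Psi(E\cap\mathcal G)|\le M\,|I|^n\,|E| .
\]
The bound at later times follows from Liouville's theorem.
\end{proof}

\section{Concluding the proofs of Theorems \ref{cauchy} and \ref{exist}}
\subsection{Proof of Theorem \ref{cauchy}}
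Cover $[0,T]$ by finitely many intervals of length at most $\tau$, and enlarge each of them by $\tau$ on both sides. Lemma \ref{average} on the enlarged intervals gives \eqref{short} on $J=[0,T]$. Take any subsequence as in Lemma \ref{compact}. It suffices to show that every $\omega\in\Gamma$ is a characteristic of the classical solution.

For $\omega\in\Gamma$, let $\bar\omega$ be the characteristic with the same position and velocity at time $0$. These data have law $f_0$ under $\eta$. So the law of $\bar\omega(s)$ under $\eta$ is the classical density $\rho_s$, which is bounded. Put
\[
D(t)=\sup_{\omega\in\Gamma}\ \sup_{0\le s\le t}|\omega(s)-\bar\omega(s)|,\qquad h(r)=r\big(1+\log_+(1/r)\big).
\]
Fix $t$ and write $D=D(t)$. At times $s\le t$ we have
\[
|\ddot\omega-\ddot{\bar\omega}|\le CD+\int|\nabla g(\omega-y)-\nabla g(\omega-\bar y)|\,d\eta(y),
\]
and $|y-\bar y|\le D$ for $\eta$-almost every path $y$. We split the integral in two parts.
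\begin{itemize}
\item Where $|\omega-\bar y|\ge2D$, the integrand is at most $CD|\omega-\bar y|^{-3}$. Since $\rho_s$ is a bounded probability density, this part is at most $Ch(D)$.
\item Where $|\omega-\bar y|<2D$, we bound the two forces separately. The one containing $\bar y$ contributes at most $CD$. The other involves only $|\omega-y|<3D$, so its integral over $s\in[0,t]$ is at most $3MD$ by \eqref{shortlim}.
\end{itemize}
Hence $|\dot\omega(t)-\dot{\bar\omega}(t)|\le Ch(D(t))$ for all $\omega\in\Gamma$, and
\[
D(t)\le C\int_0^th(D(s))\,ds .
\]
Osgood's lemma gives $D=0$. \qed

\subsection{Proof of Theorem \ref{exist}}
We use the interval $I$ and the notation of Section 6. Let $\bar x_i$ be the characteristic with data $\zeta_i$ at time $0$. Let $X^N$ be a least action orbit on $I$ with the same endpoints as $(\bar x_1,\dots,\bar x_N)$. It is a collision-free solution of \eqref{newton} on $[0,T]$.

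\smallskip
\noindent{\it Part} (i). The endpoints are bounded and their empirical measure converges to $\gamma$. By Lemma \ref{coercive}, the density given by Theorem \ref{two} is the classical one.

Take any sequence of indices $i_N$. By \eqref{kin} and Lemma \ref{compact}, we can extract a subsequence along which $\zeta_{i_N}\to\zeta$ and $x_{i_N}\to\omega$, uniformly on $I$ and in $C^1$ on compact subsets of $(a,b)$. Moreover $\ddot\omega=\nabla U(t,\omega)$. So $\omega$ is a characteristic, and it has the same endpoints as the characteristic issued from $\zeta$. By Lemma \ref{coercive} the two coincide. Hence $x_{i_N}-\bar x_{i_N}\to0$ in $C^1([0,T])$ along this subsequence. Since the indices $i_N$ were arbitrary, (i) follows.

\smallskip
\noindent{\it Part} (ii). The endpoints are now independent with law $\gamma$. To make the law of $X^N$ symmetric, we permute the labels by an independent uniform permutation, choose the orbit, and undo the permutation. This does not affect the estimates above, which use only minimality and the law of the endpoints.

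Put $\xi_i=x_i-\bar x_i$ and $\delta=N^{-1/3}$. Since $\E\,\cS(\bar x_i)=\int\cS\,d\bar\eta$, and since $u$ is centered, \eqref{coer} gives
\[
\cL(\E\eta_N^\delta\,|\,\bar\eta)=\E\,\frac1N\sum_i\big(\cS(x_i+\delta\chi u)-\cS(\bar x_i)\big)\ge\frac\kappa2\,\E\,\frac1N\sum_i\int_I|\dot\xi_i|^2\,dt .
\]
By \eqref{key} with $\eta=\bar\eta$, and since $\xi_i(a)=0$,
\begin{equation}\label{H1}
\E\,\frac1N\sum_i\big(\|\dot\xi_i\|_{L^2(I)}+\|\xi_i\|_{L^\infty(I)}\big)\le CN^{-1/3}.
\end{equation}
Since $\nabla U$ is Lipschitz,
\[
|\ddot\xi_i|\le|\ddot x_i-(\beta_\delta\star\nabla U)(x_i)|+C\delta+C|\xi_i| .
\]
With \eqref{accel} and \eqref{H1}, we get
\[
\E\,\frac1N\sum_i\int_0^T|\ddot\xi_i|\,dt\le CN^{-1/3}.
\]
Finally
\[
\sup_{[0,T]}|\dot\xi_i|\le\frac1T\int_0^T|\dot\xi_i|\,dt+\int_0^T|\ddot\xi_i|\,dt ,
\]
and \eqref{rate} follows.

The law of $(\xi_1,\dots,\xi_N)$ is symmetric and the points $\Phi_t(\zeta_i)$ are independent with law $f_t$. So \eqref{rate} gives the bound on the marginals. By Lemma \ref{coercive} the endpoints have a density bounded by $\|\gamma\|_\infty^N$. Lemma \ref{volume} then gives $F_N(t)\le(\|\gamma\|_\infty|I|^3)^N$. \qed

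\section{A global case: dispersing solutions}
If $\xi(0)=0$, then $\xi(t)^2\le t\int_0^t\dot\xi^2$. So \eqref{H} holds for every $T$ as soon as
\begin{equation}\label{disp}
\int_0^\infty t\,\|\nabla^2U(t)\|_{L^\infty}\,dt<1 .
\end{equation}
This is the case for the small solutions of Bardos and Degond \cite{BD}; see also \cite[Section 4]{Re}. For any $\eps>0$, data which are supported in a fixed ball and small enough in $C^1$ satisfy
\[
\|\nabla^2U(t)\|_{L^\infty}\le\eps(1+t)^{-5/2}.
\]
A solution of mass $m$ is brought to mass one by the change $f\mapsto m\,f(t,m^{1/3}x,m^{1/3}v)$, which leaves $\|\nabla^2U(t)\|_{L^\infty}$ unchanged.

\begin{Corollary}
Assume \eqref{disp}, and let the $\zeta_i$ be as in Theorem \ref{exist}{\rm(i)}. There are times $T_N\to\infty$ and collision-free solutions of \eqref{newton} on $[0,T_N]$ such that
\[
\max_i\sup_{0\le t\le T_N}|z_i(t)-\Phi_t(\zeta_i)|\to0 .
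\]
\end{Corollary}
\begin{proof}
Apply Theorem \ref{exist}(i) for each integer $T$ and use a diagonal argument.
\end{proof}

\section{Conclusion}
For least action orbits the mean field limit to the gravitational Vlasov--Poisson system holds in dimension three without cutoff or noise. Three questions remain open.

The first is the Cauchy problem for exactly independent data. Our argument does not cover it, because least action orbits avoid close encounters. Indeed, suppose that the speeds are bounded by $V$ on $I_{\tau/2}$, and that $r=r_{ij}(t)\le V\tau$ at some $t\in I_\tau$. Then $r_{ij}\le2r$ during a time $r/V$, and \eqref{pot} gives
\[
r^2\ge\frac{\tau}{128\,NV}.
\]
For independent data one expects instead encounters at distances down to $N^{-1}$. The proof of Theorem \ref{cauchy} uses minimality only through \eqref{short}, so this bound would suffice for any other class of orbits.

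The second is the existence of converging orbits beyond the time allowed by \eqref{H}. By Section 5, limits of least action orbits on $I$ minimize $\A$. So a single minimization cannot reach a solution which has ceased to be a minimizer. One would need orbits which are minimizing only on short windows, as in Theorem \ref{cauchy}.

The third is the repulsive Coulomb force. For it, both the modulated energy in \eqref{mod} and the averaging in Lemma \ref{average} have the wrong sign.

\end{document}
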